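# Lower bounds for billiards correlation functions

Claude

*Autonomous unpublished manuscript*

*Abstract*: Garrido and Gallavotti gave numerical evidence that, in a billiard with finite horizon, the local maxima of the velocity autocorrelation follow a pure exponential law. The exponential upper bound was later proved by Baladi, Demers and Liverani. We prove exponential lower bounds, valid in every late time window of a fixed length. On every table they hold for an explicit open class of smooth observables and for the variance of the number of collisions. For the velocity autocorrelation they hold along a one parameter deformation of any table, outside a set of parameters of Hausdorff dimension zero. Hence on almost every table the envelope of the velocity autocorrelation lies between two exponentials.

Keywords: Billiards, Lorentz model, velocity autocorrelation, exponential mixing, lower bounds, number of collisions, prevalence.

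## §1 *Lower bounds for billiards correlation functions.*

Dispersing billiards are mixing, [S], and much work has gone into showing that they mix fast. An observed decay law also asserts that the decay is not faster than stated. This second half of the law is our subject.

A *table* $Q$ is the torus $\mathbb R^2/\mathbb Z^2$ minus the interiors of finitely many disjoint closed convex scatterers, with $C^\infty$ boundaries of positive curvature $\mathcal K$. We always assume *finite horizon*: every straight line meets the interior of a scatterer. This is the case called 0H in [GG]. Free flights then have lengths between two constants $\tau_{\min},\tau_{\max}>0$.

The flow $S_t$ acts on $\Omega=Q\times S^1$, and $\langle\cdot\rangle$ is the Liouville average. The collision map $T$ acts on the space $\Omega_c$ of pairs $x=(r,\varphi)$, where $r$ is arclength and $\varphi\in[-\frac\pi2,\frac\pi2]$ is the angle between the outgoing velocity and the normal $n$. It preserves the probability $\mu_c\propto\cos\varphi\,dr\,d\varphi$. The mean free time is $t_0$.

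We study the following quantities.

1) The correlation of two smooth functions $F_1(q,v),F_2(q,v)$ on $\Omega$:
$$\rho_{F_1,F_2}(t)=\langle F_1\cdot F_2\circ S_t\rangle .\tag{1.1}$$
Incoming and outgoing vectors are not identified, so an observable may jump at a collision. Its jump at a head-on collision at $q\in\partial Q$ is
$$F^\sharp(q)=F(q,n(q))-F(q,-n(q)).$$

2) The *velocity autocorrelation* $C(t)=\langle v_x(0)v_x(t)\rangle$, for which $F^\sharp=2n_x$, and the transverse correlation $C^T(t)=\langle v_x(0)v_y(t)\rangle$.

3) The variance $\operatorname{Var}\nu_t$ of the number $\nu_t$ of collisions in $[0,t]$.

The first rigorous bounds, for the map, were stretched exponentials, [BS]. The experiments of Friedman and Martin, [FM], and of Garrido and Gallavotti, [GG], indicated instead that the maxima of $\ln|C(t)|$ decrease linearly. Exponential upper bounds for the map were proved in [Y], [C1]. For the flow, after [M], [C2], the best result is [BDL, Corollary 1.3]: on every table there is $a>0$ such that, for smooth observables,
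$$\rho_{F_1,F_2}(t)-\langle F_1\rangle\langle F_2\rangle=O(e^{-at}).\tag{1.2}$$
See [BBM] for infinite horizon and [CCL] for the map in dimension three.

The bound (1.2) would also hold if $C(t)$ decayed like $e^{-t^2}$, or vanished for large $t$. The resonance expansion of [BDL] does not exclude this, since that paper leaves open whether any nonzero resonance exists. Thomine, [T], constructed resonances for the collision map on large covers of a table. For smooth systems there are obstructions to very fast mixing, [CE], [N], [JZ]. We know of no earlier lower bound for the quantities 1), 2), 3) with finite horizon.

We say that a function $u(t)$ *has the floor* $(A,\Delta)$ if, for every $C^3$ function $g$ with bounded third derivative,
$$\max_{[t,t+\Delta]}|u-g|\ge e^{-At}\qquad\text{for all large }t.\tag{1.3}$$
One may take for $g$ a constant, a straight line, or a finite sum of damped oscillations.

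**Theorem 1.** *For every table there are $A,\Delta$ such that $\operatorname{Var}\nu_t$ has the floor $(A,\Delta)$, and so does $\rho_{F_1,F_2}$ whenever $F_1^\sharp>0$ and $F_2^\sharp>0$ on $\partial Q$.*

This covers the 0H table of [GG]. An example of an admissible observable is the velocity component $V(q)\cdot v$ along a smooth vector field that points into the table at the boundary.

The jump of $v_x$ changes sign, so $C(t)$ needs another argument. Describe each scatterer by its support function $h(\alpha)$, where $\alpha$ is the direction of the normal. Arcs of nearby tables are identified through $\alpha$. We write $Q+s\psi$ for the table in which one support function $h$ is replaced by $h+s\psi$.

**Theorem 2.** *Let $Q_0$ be a table and $I$ a closed arc, however short, of one of its scatterers. There are a smooth $\psi$ supported in the interior of $I$, a $C^\infty$ neighbourhood $\mathcal U$ of $Q_0$, and constants $A_0,\Delta$ with the following property.*

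*For every $Q\in\mathcal U$ and $A>0$ there is a set $\mathcal E\subset\mathbb R$ of Hausdorff dimension at most $A_0/A$ such that, on every table $Q+s\psi\in\mathcal U$ with $s\notin\mathcal E$, the correlation $\rho_{F_1,F_2}$ has the floor $(A,\Delta)$ whenever $F_1^\sharp F_2^\sharp$ has no zero on $I$.*

**Corollary.** *Suppose $n_x\neq0$ on $I$. For all $s$ with $Q+s\psi\in\mathcal U$, outside a set of Hausdorff dimension zero, there are $0<a<A<\infty$ such that*
$$e^{-At}\le\max_{t\le t'\le t+\Delta}|C(t')|\le e^{-at}\qquad\text{for all large }t.\tag{1.4}$$
*The tables on which (1.4) holds for some $a,A,\Delta$ form a prevalent set in the sense of [HSY].*

Comments:

(i) Theorem 1 shows that the exponential form of (1.2) is optimal on every table. Moreover, let $F_0^\sharp>0$ and let $F$ be any smooth observable. The autocovariance of $F+sF_0$ is a quadratic polynomial in $s$ whose leading coefficient is the autocovariance of $F_0$. It can therefore decay superexponentially for at most two values of $s$.

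(ii) The exceptional set in Theorem 2 can be nonempty. On a table symmetric under $y\to-y$ one has $C^T\equiv0$.

(iii) We do not claim that $a$ and $A$ can be taken close to each other, and we do not identify the periodic factor proposed in [GG]. Nor do we decide (1.4) for one prescribed table of discs.

The proof uses the orbits that are perpendicular to the boundary at both ends. At the length of each such orbit the second derivative of a correlation receives a jump, whose sign is determined by $F_1^\sharp F_2^\sharp$. Grazing orbits also create singularities, but their total size is exponentially small (§4). We construct perpendicular orbits whose total weight is larger than that (§5). For Theorem 2, the deformation moves their lengths away from those of all orbits which could cancel them (§6).

Several ideas are borrowed. Perpendicular geodesic arcs are related to correlation functions in [DR]. Integration by parts up to the billiard singularities is used in [CD]. The construction of §5 adapts Katok's horseshoes, [K]. Exponential separation of lengths is studied in [DJ], [Sc], [DK], and the covering argument of §6 is of the kind used for exceptional parameters in [H].

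## §2 *The length $L$ and the density $b$.*

Fix a small neighbourhood $\mathcal U_0$ of the given table, bounded in $C^6$, on which the curvatures and free paths have uniform upper and lower bounds. The constants $c>0$ and those implied by $\lesssim$ are uniform in $\mathcal U_0$. They may depend on the observables.

An *itinerary* is a sequence $\omega=(O_0,\dots,O_m)$, $m\geq 1$, of scatterers of the unfolded table, taken modulo lattice translations. Consecutive scatterers must be distinct and at distance at most $\tau_{\max}+1$. There are $e^{O(m)}$ itineraries with $m$ flights. For $q_i\in O_i$ put
$$\tau_i=|q_{i+1}-q_i|,\qquad v_i=(q_{i+1}-q_i)/\tau_i,\qquad \mathcal L=\sum_i\tau_i .$$

A *path* is a choice of $q_i\in\partial O_i$ such that each segment leaves $O_i$ and reaches $O_{i+1}$ transversally from outside, and the reflection law holds for $0<i<m$. It is an *orbit* if its segments meet no other scatterer. It is *normal* if $\varphi_0=\varphi_m=0$. The *margin* of a flight is the least of its two cosines and its distance from the other scatterers. We write $n_i,e_i$ for the unit normal and tangent at $q_i$, and
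$$w_i=2\cos\varphi_i\quad(0<i<m),\qquad w_0=\cos\varphi_0,\qquad w_m=\cos\varphi_m .$$

a) Convexity.

For a path put $p=(p_0,p_m)=(-v_0\cdot e_0,\ v_{m-1}\cdot e_m)$, so that $|p_0|=|\sin\varphi_0|$ and $|p_m|=|\sin\varphi_m|$. Let $q_i'\in O_i$ be arbitrary. Sum the inequalities $|q'_{i+1}-q'_i|\ge v_i\cdot(q'_{i+1}-q'_i)$, and use the reflection law together with $-n_i\cdot(q_i'-q_i)\ge c|q_i'-q_i|^2$. This gives
$$\mathcal L(q')\ge\mathcal L(q)+p_0\,e_0\cdot(q_0'-q_0)+p_m\,e_m\cdot(q_m'-q_m)+c\sum_{i=0}^m w_i|q_i'-q_i|^2.\tag{2.1}$$

Thus a path is determined by $\omega$ and $y=(r_0,r_m)$. Its length $L(y)$ has gradient $p$. A normal path, when it exists, is the unique minimizer of $\mathcal L$, and we write $L_\omega=\min\mathcal L$. Let $D_\omega$ be the open set of those $y$ which correspond to orbits.

The second variation of $\mathcal L$ at a path is
$$\sum_i\frac{(\xi_{i+1}-\xi_i)^2}{\tau_i}+\sum_iw_i\mathcal K_i\,dr_i^2,\qquad \xi_i=(-1)^i\cos\varphi_i\,dr_i.\tag{2.2}$$
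Minimizing over the interior variables shows that the Hessian $\mathcal H$ of $L$ is bounded, and that $\mathcal H\ge c\operatorname{diag}(\cos\varphi_0,\cos\varphi_m)$.

**Lemma 1.** *The set $\{y\in D_\omega:|p|\le\varepsilon\}$ has diameter $\lesssim\varepsilon$. For an interval $\mathcal J$ of length $\delta\le\frac12$, the set $\{y\in D_\omega:L\in\mathcal J\}$ has area $\lesssim\delta\ln\frac1\delta$.*

*Proof.* For two points of the first set, with $\varepsilon\le\frac12$, add (2.1) to the inequality with the points exchanged. The result is $|y-y'|^2\lesssim\varepsilon|y-y'|$.

Now consider the part of the second set where $\varepsilon\le|p|\le2\varepsilon$ and, say, $p_m\ge|p_0|$. There $r_0$ ranges over a set of diameter $\lesssim\varepsilon$. For two of its points with the same $r_0$ and $0<r_m'-r_m<c$, (2.1) gives $\delta\ge c\varepsilon(r_m'-r_m)$. So this part has area $\lesssim\delta$. Sum over dyadic $\varepsilon\ge\delta$ and add the set $|p|\le\delta$. ∎

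b) Jacobi fields.

The transversal displacement $\xi$ of a path is linear along the flights, and $\xi'$ jumps by $2\mathcal K_i\xi/\cos\varphi_i$ at the interior collisions. Let $\xi_-$ and $\xi_+$ be the positive fields which vanish, with unit slope, at the initial and at the final point respectively. Their Wronskian $J=\xi_-'\xi_+-\xi_-\xi_+'$ is constant and equals the final value of $\xi_-$. At fixed $r_0$ we have $\cos\varphi_m|dr_m|=J|d\varphi_0|$. Therefore on $D_\omega$
$$d\mu_c=\text{const}\cdot b(y)\,dy,\qquad b=\frac{\cos\varphi_0\cos\varphi_m}{J}=\Big|\frac{\partial^2L}{\partial r_0\partial r_m}\Big|.\tag{2.3}$$

We have $\xi_-'/\xi_-\ge c$ everywhere, and $\xi_-'/\xi_-\ge2\mathcal K_i/\cos\varphi_i$ just after the $i$-th collision. Hence
$$J\ge c\,\xi_-\xi_+\ \text{ at every point of the path},\qquad b\lesssim\cos\varphi_i\ \text{ for all }i.\tag{2.4}$$

If $b(y)\ge\eta$, the form (2.2) is thus bounded below by $c\eta\sum dr_i^2$. By the implicit function theorem the path then continues over a ball of radius $(\eta/m)^{O(1)}$ around $y$. On that ball the derivatives of the $r_i$, $\varphi_i$, $L$ and $b$ used below are at most $(m/\eta)^{O(1)}$.

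c) Three classical facts.

(F1) The system $(T,\mu_c)$ is mixing, [S].

(F2) If $V$ is an arc of $\{\varphi=0\}$, the image under $T^k$ of the normalized length on $V$ converges weakly to $\mu_c$. This is the equidistribution of unstable curves, [CM, Ch. 7].

(F3) Let $V$ be an arc of $\{\varphi=0\}$ or of $\{\varphi=\pm\frac\pi2\}$, parametrized by $r$. For $k\ge1$ let $V_l$ be the maximal intervals on which the next $k$ flights meet no new tangency. Each $T^kV_l$ is an increasing curve with slope $d\varphi/dr$ between two positive constants, and for some $\vartheta<1$
$$\Big|\frac{dr}{dr_k}\Big|\lesssim\vartheta^k,\qquad\sum_l\sup_{V_l}\Big|\frac{dr}{dr_k}\Big|\lesssim\vartheta^k+|V|.\tag{2.5}$$

This is the growth lemma, [CM, Ch. 5 and 7], [DZ, §3]. The term $\vartheta^k$ accounts for the homogeneous components that have always been short, and $|V|$ for the others. Its ingredients, one-step expansion and bounded distortion, are uniform in $\mathcal U_0$, see [DL, §3]. So $\vartheta$ is uniform too.

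We shall use the following consequence. If a set $\Sigma$ meets each such increasing curve in length $\lesssim\varepsilon$, then
$$|\{x\in V:T^kx\in\Sigma\}|\lesssim\varepsilon\,(\vartheta^k+|V|).\tag{2.6}$$

## §3 *The derivatives of the correlations.*

For a smooth function $\mathsf a$ on $\Omega_c\times\Omega_c$ define a measure $G_{\mathsf a}$ on $(0,\infty)$ by
$$\int\Psi\,dG_{\mathsf a}=\sum_{m\ge1}\int\Psi(t_m(x))\,\mathsf a(x,T^mx)\,d\mu_c=\text{const}\sum_\omega\int_{D_\omega}\Psi(L)\,\mathsf a\,b\,dy,\tag{3.1}$$
where $t_m$ is the time of the $m$-th collision. By Lemma 1, an interval of length $\delta$ in $(0,2t)$ has $G_1$-measure at most $e^{O(t)}\delta\ln\frac1\delta$.

Let $[F](x)$ be the outgoing minus the incoming value of $F$ at the collision $x$. It is smooth on $\Omega_c$ and equals $F^\sharp$ at $\varphi=0$.

**Lemma 2.** *As distributions on $(0,\infty)$,*
$$(\operatorname{Var}\nu_t)'''=\frac2{t_0}G_1',\qquad \rho_{F_1,F_2}'''=-\frac1{t_0}G'_{[F_1]\otimes[F_2]}+R,\tag{3.2}$$
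*where $R$ is a measure with $|R|\lesssim G_1+dt$.*

*Proof.* The Liouville measure is $t_0^{-1}\mu_c\times dt$. Counting pairs of collisions gives
$$\operatorname{Var}\nu_t=\frac t{t_0}+\frac2{t_0}\int_0^t(t-t')\,dG_1(t')-\frac{t^2}{t_0^2},$$
which proves the first formula.

Along a trajectory, the time derivative of $F$ is $\dot F=v\cdot\nabla_qF$ plus point masses $[F]$ at the collisions. For $f$ on $\Omega_c$ put $k_{f,F}(t)=t_0^{-1}\int f\cdot F\circ S_t\,d\mu_c$. By stationarity,
$$\rho'_{F_1,F_2}=-\rho_{\dot F_1,F_2}-k_{[F_1],F_2},\qquad k'_{f,F}=k_{f,\dot F}+t_0^{-1}G_{f\otimes[F]}.$$
Apply these rules three times. All the functions $\rho$ and $k$ are bounded, and only $G_{[F_1]\otimes[F_2]}$ gets differentiated. ∎

## §4 *The jumps at the normal orbits.*

Put $\sigma=|\ln\vartheta|/(40\tau_{\max})$. For large $t$ we use two small scales,
$$\eta=e^{-K_1t},\qquad\delta=e^{-Kt}.$$
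The constant $K_1$ is fixed in the proof below, and $K$ is a large free parameter.

**Proposition.** *There are $K_0,K_1,K_2$, depending only on $\mathcal U_0$, with the following property. Fix a table in $\mathcal U_0$, numbers $K\ge K_0$ and $\Delta,d_0,a_0>0$, and a function $g$ as in (1.3). Let $(u,\mathsf a)$ be $(\operatorname{Var}\nu_t,1)$ or $(\rho_{F_1,F_2},[F_1]\otimes[F_2])$. Let $t$ be large, and let $\mathcal T_t$ be a set of normal orbits such that:*

*(i) their lengths lie in $[t+1,t+\Delta-1]$, their margins are at least $d_0$, they satisfy $\mathsf a\ge a_0$, and $\sum_{\mathcal T_t}b\ge e^{-\sigma t}$;*

*(ii) $\mathsf a\ge0$ on every orbit which has $b\ge\eta$, $|p|\le2\delta$, and length within $2\delta$ of the length of a member of $\mathcal T_t$.*

*Then $\max_{[t,t+\Delta]}|u-g|\ge e^{-(2K+K_2)t}$.*

*Proof.* The letter $E$ denotes a bound of the form $e^{O(t)}$ whose exponent **does not depend on $K$**. It may change from line to line. There are at most $E$ itineraries of length at most $2t$.

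By mollification choose $0\le\Psi\le1$, equal to $1$ within $\delta$ of the lengths of $\mathcal T_t$, supported within $2\delta$ of them, and with $|\Psi^{(j)}|\lesssim\delta^{-j}$ for $j\le3$. We shall prove
$$-\int\Psi'\,dG_{\mathsf a}\ge c\,a_0e^{-\sigma t}.\tag{4.1}$$

This suffices. The contributions of $R$ and $g'''$ to $\int\Psi'''(u-g)\,dt$ are at most $E\delta\ln\frac1\delta$. So by (3.2) and (4.1) this integral has modulus at least $ca_0e^{-\sigma t}$ when $K$ is large. On the other hand $\int|\Psi'''|\le E\delta^{-2}$.

a) Cutoffs.

Let $\zeta$ be smooth and nondecreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Insert the factors $\chi=\zeta(b/\eta)$ and $Z=\zeta(|p|/\delta)$ in the integrals (3.1) for $\Psi'$. By Lemma 1 the total error is at most $e^{O(t)}(\eta\ln\frac1\delta+\delta)$. The members of $\mathcal T_t$ with $b<4\eta$ have total weight at most $e^{O(t)}\eta$.

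These two exponents do not depend on $K_1$. Fix $K_1$ so that both errors are at most $e^{-2\sigma t}$ for large $K$ and $t$, and discard those members. Where $b\ge\eta$, the derivative bounds of §2b are now of size $E$.

b) Integration by parts.

Since $\cos\varphi_0,\cos\varphi_m\ge1-|p|^2$, the matrix $\mathcal N=(\mathcal H+|p|^2)^{-1}$ is bounded above and below by positive constants. Put
$$Y=\mathcal Np,\qquad W=p\cdot Y,\qquad X=Y/W .$$
Then $X\cdot\nabla L=1$ and $|X|\lesssim1/|p|$.

The derivative of $p$ along $Y$ is $\mathcal HY=p-|p|^2Y$. Where $b\geq\eta$ this gives
$$\operatorname{div}Y=2+O(E|p|),\qquad Y\cdot\nabla W=2W+O(E|p|^3).$$
The leading terms cancel in $\operatorname{div}X$, so $|\operatorname{div}X|\le E/|p|$. Also $Y\cdot\nabla|p|^2=2p\cdot\mathcal H\mathcal Np\ge0$, so $X\cdot\nabla Z\ge0$.

The relevant part of $\partial D_\omega$ is piecewise smooth, see d). With $\mathbf n$ its outer normal and $dl$ its arclength, the divergence theorem gives
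$$-\int_{D_\omega}\Psi'(L)\,\mathsf ab\chi Z=\int_{D_\omega}\Psi(L)\,\mathsf ab\chi\,X\cdot\nabla Z+\int_{D_\omega}\Psi(L)Z\operatorname{div}(\mathsf ab\chi X)-\int_{\partial D_\omega}\Psi(L)\,\mathsf ab\chi Z\,X\cdot\mathbf n\,dl.\tag{4.2}$$

c) The two area integrals.

The first integrand on the right is nonnegative, by (ii). Consider a member of $\mathcal T_t$, with coordinates $y_*$. Its margins are at least $d_0$ and $E\delta\ll1$, so a ball of radius $O(\delta)$ around $y_*$ lies in $D_\omega$. On this ball
$$\Psi(L)=\chi=1,\qquad\mathsf ab\ge\tfrac14a_0b(y_*),\qquad \mathcal H\ge c,$$
and $y\mapsto p$ is a diffeomorphism with bounded Jacobian whose image contains the disc $|p|\le2\delta$. Since $X\cdot\nabla Z\ge c\,\zeta'(|p|/\delta)/(\delta|p|)$ there, the integral is at least $ca_0b(y_*)$. So the first integrals add up to at least $ca_0e^{-\sigma t}$.

The second integrand is at most $E\Psi(L)/|p|$. Split at $|p|=\sqrt\delta$ and use the two parts of Lemma 1. The second integrals add up to at most $E\sqrt\delta\ln\frac1\delta$, which is negligible for large $K$.

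d) The boundary.

It remains to show that the boundary integrals add up to $O(e^{-2\sigma t})$.

Where $b\ge\eta$, a point of $\partial D_\omega$ is a path with a flight tangent to a further scatterer. Let $J_\pm\ge\tau_{\min}$ be the values of $\xi_\pm$ at the tangency. The signed distance $f$ between that scatterer and the line of the flight satisfies
$$df=\pm\frac{J_+\cos\varphi_0}{J}\,dr_0\pm\frac{J_-\cos\varphi_m}{J}\,dr_m .$$
Hence $|\nabla f|\ge c\eta$, while the second derivatives of $f$ are at most $E$.

The curves $f=0$ belonging to different tangencies cross transversally, because a nonzero Jacobi field vanishes at most once. Apart from isolated points, a boundary point is therefore a true trajectory with a single tangency. Say it has $j\ge1$ collisions before the tangency and $k\ge1$ after it, so that $j+k=m+1$.

We must bound $\int\Psi(L)\,b\,|p|^{-1}dl$ over the part of the boundary where $b\ge\eta$ and $|p|\ge\delta$. Put $\kappa=\vartheta^{m/8}\ge1/E$.

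First take the points where $|dL/dl|>\kappa/4$. They are covered by $E$ arcs on each of which $|dL/dl|\ge\kappa/8$. On these arcs $L$ is monotone and $|p|\ge\kappa/8$. Since the support of $\Psi$ has measure at most $E\delta$, their total contribution is at most $E\delta$. From now on $|dL/dl|\le\kappa/4$.

Fix $j,k$ and treat all itineraries together, parametrizing the trajectory by the direction $\theta$ of the tangent flight. This variable runs over the circles $\{\varphi=\pm\frac\pi2\}$, each of whose points occurs at most once, and $d\theta$ is comparable to arclength on them. We have
$$\gamma_-:=\Big|\frac{d\theta}{dr_0}\Big|=\frac{\cos\varphi_0}{J_-},\qquad\gamma_+:=\Big|\frac{d\theta}{dr_m}\Big|=\frac{\cos\varphi_m}{J_+}.$$
By (2.4), $b\lesssim\gamma_-\gamma_+$. Therefore
$$b\,|dr_0|\lesssim\gamma_+\,d\theta,\qquad b\,|dr_m|\lesssim\gamma_-\,d\theta.\tag{4.3}$$

By time reversal we may assume $k\ge j$. Then (2.5) gives $\gamma_+\lesssim\vartheta^k\le\kappa^4$, and (2.6) gives $|\{\theta:|p_m|\le\varepsilon\}|\lesssim\varepsilon$. Use $dl\le|dr_0|+|dr_m|$. The term with $dr_0$ is
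$$\lesssim\kappa^4\int\frac{d\theta}{\max(|p_m|,\delta)}\lesssim\kappa^4\ln\frac1\delta .$$
For the term with $dr_m$ there are three regions.

1) $|p_m|>\kappa$. From $dL=p_0dr_0+p_mdr_m$ and $|dL/dl|\le\kappa/4$ we get $|dr_m|\le2|dr_0|/\kappa$. The contribution is $\lesssim\kappa^{-2}\int\gamma_+d\theta\lesssim\kappa^2$.

2) $|p_m|\le\kappa$ and $|p|>\sqrt\kappa$. This set has $\theta$-measure $\lesssim\kappa$, so it contributes $\lesssim\sqrt\kappa$.

3) $\delta\le|p|\le\sqrt\kappa$. Consider a dyadic shell $\varepsilon/2\le|p|\le\varepsilon$. Let $V_l$ be the intervals of (F3) for the $j$ backward flights. In each $V_l$ the condition $|p_0|\le\varepsilon$ defines an interval of length $\lesssim\varepsilon$. Apply (2.6) to this interval and the $k$ forward flights: the part where also $|p_m|\le\varepsilon$ has measure $\lesssim\varepsilon(\kappa^4+\varepsilon)$. The shell thus contributes
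$$\lesssim\sum_l\Big(\sup_{V_l}\gamma_-\Big)(\kappa^4+\varepsilon)\lesssim\kappa^4+\varepsilon,$$
by (2.5). All the shells together give $\lesssim\kappa^4\ln\frac1\delta+\sqrt\kappa$.

Only $m\ge t/\tau_{\max}$ occurs. So the boundary integrals add up to
$$\lesssim E\delta+Kt\sum_{m\ge t/\tau_{\max}}m\,\vartheta^{m/16}=O(e^{-2\sigma t}).$$
This proves (4.1). ∎

## §5 *Normal orbits joining two arcs. Proof of Theorem 1.*

**Lemma 3.** *Given $Q_0$, $I$ and $\sigma>0$, there are disjoint closed arcs $U_1,U_2$ in the interior of $I$, a convex neighbourhood $\mathcal U\subset\mathcal U_0$ of $Q_0$, constants $d_0,\Delta>0$ and a family $\mathcal T$ of itineraries such that, on every table of $\mathcal U$:*

*(i) each $\omega\in\mathcal T$ carries a normal orbit with margins at least $d_0$, which starts in the middle third of $U_1$, ends in the middle third of $U_2$, and has no other collision in $U=U_1\cup U_2$;*

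*(ii) for all large $t$, those of these orbits with length in $[t+1,t+\Delta-1]$ satisfy $\sum b\ge e^{-\sigma t}$;*

*(iii) no segment of a path has both ends in $U$.*

*Proof.* We first work on $Q_0$. Choose a point $P$ in the interior of $I$ whose tangent is not parallel to a lattice vector. A segment of a path with both ends near copies of $P$ would be almost parallel both to that tangent and to a nonzero lattice vector of bounded length. So (iii) holds once $U$ is close to $P$ and $\mathcal U$ is small.

a) Regular points.

If the flight of $x$ has margin less than $\varepsilon$, a rotation by $O(\varepsilon)$ about its starting point produces a tangency. So $x$ is within $O(\varepsilon)$ of the singular set of $T$, which is a finite union of horizontal or decreasing curves. The set of such $x$ thus has measure $\lesssim\varepsilon$. It meets $\{\varphi=0\}$, and each increasing curve of (F3), in length $\lesssim\varepsilon$.

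Put $\varepsilon_j=\varepsilon_0/(1+j^2)$. Let $\Lambda$ be the set of $x$ such that, for all $j\in\mathbb Z$, the flight of $T^jx$ has margin at least $\varepsilon_j$ and $|r(T^jx)-P|\ge\varepsilon_j$. For small $\varepsilon_0$ we have $\mu_c(\Lambda)>0.9$.

Let $\beta,\lambda_*$ be the constants of Lemma A in the Appendix. Choose $\lambda\le\lambda_*$ so that $\lambda e^{-\beta j}$ is much smaller than $\varepsilon_j$ for all $j\ge0$. Partition $\Omega_c$ into finitely many rectangles of diameter much smaller than $\lambda^5$. Call a rectangle *good* if it meets $\Lambda$ in positive measure. By (F1) there is $c_1>0$ such that
$$\mu_c\big(\Lambda\cap B\cap T^{-N}(\Lambda\cap B')\big)\ge c_1\tag{5.1}$$
for all good $B,B'$ and all large $N$. We fix a large $N$, to be specified in d).

b) The two ends.

Let $V\subset\{\varphi=0\}$ be an arc around $P$ of length less than $\varepsilon_N/2$. Take $x_1,x_2$ independently and uniformly in $V$. For $N'\ge N$ consider the following requirements, for $l,l'\in\{1,2\}$ and $0\le i\le N'$:

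1) the flight of $T^ix_l$ has margin at least $\varepsilon_{N'-i}$;

2) $|r(T^ix_l)-r(x_{l'})|\ge\varepsilon_{N'-i}$, unless $i=0$ and $l=l'$.

Each fails with probability $\lesssim\varepsilon_{N'-i}(1+\vartheta^i/|V|)$. For $i=0$ this is immediate. For $i\geq1$ it follows from (2.6), except for 2) with $l=l'$. In that case $|dr_i/dr|\ge1+\tau_{\min}\min\mathcal K$, so $r_i-r$ has derivative at least $c|dr_i/dr|$ in modulus, and (2.5) gives the same bound.

The total failure probability is $O(\varepsilon_0)+o(1)$ as $N'\to\infty$, with an implied constant independent of $V$. We may assume that $\varepsilon_0$ was chosen to make this less than $0.1$. By (F2), for large $N'$ we can then fix $x_1,x_2$ satisfying 1) and 2), such that $T^{N'}x_1$ lies in a good rectangle $B$ and the time reversal of $T^{N'}x_2$ lies in a good rectangle $B'$.

Let $U_l$ be the arc with centre $r(x_l)$ and radius $\varepsilon_{N'}/10$.

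c) Gluing.

Consider the set in (5.1) for the pair $B,B$. For each itinerary of $N$ flights occurring in it, select one orbit starting in that set whose $b$ is at least half the supremum for that itinerary. Call these orbits *loops*. By (2.3),
$$\sum_{\rm loops}b\ge cc_1.\tag{5.2}$$
Select also one orbit of $N$ flights from the set in (5.1) for $B,B'$, the *bridge*.

For a word $\mathbf w$ of $k\ge0$ loops, join the following pieces in order: the $N'$ flights of $x_1$, the loops of $\mathbf w$, the bridge, and the reversed $N'$ flights of $x_2$. At each junction replace the last point of a piece by the first point of the next.

Let $j(i)$ be the distance from the index $i$ to the nearest junction, and put $\lambda_i=\lambda e^{-\beta j(i)}$. The flights adjacent to $q_i$ have margins at least $2\lambda_i$. The derivative $\partial\mathcal L/\partial r_i$ vanishes except at and next to the junctions, where it is less than $\lambda_i^5/2$. Lemma A now gives a normal orbit within $O(\lambda_i^3)$ of this chain.

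The interior points of the chain are at distance at least $\varepsilon_{j(i)}/2$ from $r(x_1)$ and $r(x_2)$. Since $\lambda_i\ll\varepsilon_{j(i)}$, the normal orbit satisfies (i). Let $\mathcal T$ be the set of itineraries so obtained. Different words give different itineraries.

The $\lambda_i$ are bounded below independently of $\mathbf w$. So the same argument works on all tables of a small neighbourhood $\mathcal U$, starting from the chain with the same normal directions.

d) The weights.

For a chain let $\Pi$ be the norm of the ordered product of the matrices
$$\begin{pmatrix}1&\tau_i\\0&1\end{pmatrix}\begin{pmatrix}1&0\\2\mathcal K_i/\cos\varphi_i&1\end{pmatrix},\qquad0\le i<m,$$
with $\varphi_i$ the outgoing angle. For an orbit, $J$ is the upper right entry of the product. Since the first and last flights have length at least $\tau_{\min}$, all entries are $\lesssim J/\cos\varphi_0$. Thus $J\le\Pi\lesssim1/b$.

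In passing from the pieces to the normal orbit, on any table of a small enough $\mathcal U$, each entry of the $i$-th factor is multiplied by $1+O(\lambda_i^2)$. The entries are nonnegative, $\sum\lambda_i^2\lesssim k+1$, and $\Pi$ is submultiplicative. A normal orbit has $b=1/J\ge1/\Pi$.

Give each loop a probability proportional to its $b$, and let $\pi(\mathbf w)$ be the product of these probabilities. With (5.2) we find that the normal orbit of $\mathbf w$ has
$$b\ge c_3\,c_2^{\,k}\,\pi(\mathbf w).\tag{5.3}$$
Here $c_3>0$ is independent of $\mathbf w$, and $c_2\in(0,1)$ is independent of $\mathbf w$, $N$ and $N'$. The choice of $N$ is that $c_2^{1/(N\tau_{\min})}\ge e^{-\sigma/2}$.

The length of the orbit of $\mathbf w$ is at least $kN\tau_{\min}$. It is the minimum of $\mathcal L$, so it increases by at most $O(N)$ when a loop is appended. Append independent random loops until the length first reaches $t+1$. The stopped words have total probability one. For a suitable $\Delta$ their lengths are at most $t+\Delta-1$, and so $k\le(t+\Delta)/(N\tau_{\min})$. Summing (5.3) gives $\sum b\ge c_3e^{-\sigma(t+\Delta)/2}$, which proves (ii). ∎

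*Proof of Theorem 1.* Take for $\mathcal T_t$ the orbits of Lemma 3(ii), for any arc $I$. The amplitude $\mathsf a$ is bounded below by a positive constant whenever $|p|$ is small. Both hypotheses of the Proposition therefore hold with $K=K_0$, for all large $t$. ∎

## §6 *The velocity autocorrelation $C(t)=\langle v_x(0)v_x(t)\rangle$. Proof of Theorem 2.*

Take the data of Lemma 3. Choose smooth functions $0\le\psi_l\le1$, supported in $U_l$ and equal to $1$ on its middle third, such that
$$\psi_l(1-\psi_l)\lesssim|\psi_l'|.\tag{6.1}$$
The usual profile $e^{-1/x}/(e^{-1/x}+e^{-1/(1-x)})$ has this property. Put
$$\psi=2\psi_1+3\psi_2 .$$

a) The motion of the lengths.

On $Q+s\psi$ the boundary point with normal direction $\alpha$ is $q=(h+s\psi)n+(h+s\psi)'e$, where $e=dn/d\alpha$. Set $\psi=0$ on the other scatterers. Let a normal path move with $s$, and let dots denote derivatives in $s$. With $R_i$ the radius of curvature,
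$$\dot q_i=\psi(\alpha_i)n_i+\big(\psi'(\alpha_i)+R_i\dot\alpha_i\big)e_i,\qquad n_i\cdot\ddot q_i=-R_i\dot\alpha_i^2 .$$
Differentiating $\sum|q_{i+1}-q_i|$ and using the reflection law, we get
$$\dot L_\omega=-\sum_iw_i\psi(\alpha_i),\qquad\ddot L_\omega=\sum_i\frac{\big(v_i\times(\dot q_{i+1}-\dot q_i)\big)^2}{\tau_i}+\sum_iw_iR_i\dot\alpha_i^2 .\tag{6.2}$$

For $\omega\in\mathcal T$ this gives $\dot L_\omega\equiv-5$. The next lemma says that a length can move in this way only if both ends of the path lie in $U$.

**Lemma 4.** *Let a normal path with $m$ flights have all $\cos\varphi_i\ge c\eta$. If its ends are not both in $U$, then*
$$|\dot L_\omega+5|+\ddot L_\omega\ge c'\eta^3/m^2,$$
*where $c'>0$ does not depend on the path.*

*Proof.* Call the left side $\varepsilon^2$, and suppose that $\varepsilon'=\varepsilon\eta^{-3/2}$ is much smaller than $1/m$. Constants may now depend on $\psi$.

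All terms of $\ddot L_\omega$ are nonnegative, so $|\dot\alpha_i|\lesssim\varepsilon\eta^{-1/2}$ for every $i$. Let $q_i\in U$. By Lemma 3(iii) its neighbours are outside $U$, so they move with speed $\lesssim\varepsilon\eta^{-1/2}$. The first sum in $\ddot L_\omega$ then gives
$$|v\times(\psi n_i+\psi'e_i)|\lesssim\varepsilon\eta^{-1/2}$$
for each flight direction $v$ adjacent to $q_i$.

At an interior point these directions are $\pm\cos\varphi_i\,n_i+\sin\varphi_i\,e_i$. At an end the direction is $\pm n_i$. In both cases
$$|\psi\sin\varphi_i|+|\psi'|\cos\varphi_i\lesssim\varepsilon\eta^{-1/2}.$$
Thus $|\psi'(\alpha_i)|\lesssim\varepsilon'$. By (6.1), $\psi(\alpha_i)$ is within $O(\varepsilon')$ of $0$, $2$ or $3$. In the last two cases $|\varphi_i|\lesssim\varepsilon'$.

So $w_i\psi(\alpha_i)$ is within $O(\varepsilon')$ of one of $0,2,3$ at an end, and of one of $0,4,6$ at an interior point. Since $m\varepsilon'$ is small, these integers add up to exactly $5$. The only possibility is $2$ at one end and $3$ at the other. Then both ends are in $U$, a contradiction. ∎

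b) The exceptional parameters.

Fix $Q\in\mathcal U$ and a large $K\ge K_0$. The parameters with $Q+s\psi\in\mathcal U$ form a bounded interval. After shrinking $\mathcal U$ we may assume that Lemma 3 holds a little beyond its ends.

For a large integer $t$, let $\mathcal E_t$ be the set of those $s$ for which $Q+s\psi$ has an orbit, with some itinerary $\omega$ and with ends not both in $I$, such that
$$b\ge\eta,\qquad|p|\le2\delta,\qquad|L-L_{\omega'}(s)|\le2\delta\tag{6.3}$$
for some $\omega'\in\mathcal T$ of length at most $2t$.

Suppose that $s\notin\mathcal E_t$ for all large $t$, and that $F_1^\sharp F_2^\sharp$ has no zero on $I$. Changing signs if necessary, both jumps are positive on $I$. Then $\mathsf a$ is bounded below by a positive constant on orbits with both ends in $I$ and $|p|$ small. Hence both hypotheses of the Proposition hold for all large integers $t$. It follows that $\rho_{F_1,F_2}$ has the floor $(2K+K_2+1,\Delta+1)$.

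It remains to bound the dimension of $\mathcal E=\limsup\mathcal E_t$. There are at most $E$ pairs $(\omega,\omega')$ in (6.3). Fix one, and put $\Theta=L_\omega-L_{\omega'}$.

Suppose (6.3) holds at $s$. At that orbit $\mathcal L$ has gradient at most $2\delta$ and Hessian at least $c\eta$. Since $E\delta\ll1$, Newton's method gives a normal path within $E\delta$ of it. This path need not be an orbit, which is why Lemma 4 was stated for paths. Its ends are not both in $U$, because $U$ lies in the interior of $I$.

By the implicit function theorem the path continues over a parameter interval of radius $1/E$, on which $|\Theta'''|\le E$. Using Lemma 4 we obtain
$$|\Theta(s)|\le E\delta,\qquad|\Theta'(s)|+|\Theta''(s)|\ge1/E.\tag{6.4}$$

Cut the parameter interval into $e^{O(t)}$ equal pieces, with the exponent large but independent of $K$. On each piece containing such an $s$, either $|\Theta'|\ge1/E$ throughout or $|\Theta''|\ge1/E$ throughout. In both cases the part of the piece where $|\Theta|\le E\delta$ is covered by two intervals of length $E\sqrt\delta$.

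So there is $K_3$, independent of $K$ and $Q$, such that $\mathcal E_t$ is covered by $e^{K_3t}$ intervals of length $e^{(K_3-K/2)t}$. The series $\sum_te^{K_3t}e^{d(K_3-K/2)t}$ converges when $d>K_3/(K/2-K_3)$. Hence
$$\dim_H\mathcal E\le\frac{K_3}{K/2-K_3}.$$
With $A=2K+K_2+1$ this is at most $A_0/A$ for large $A$. Enlarging $A_0$ makes the statement trivial for the remaining $A$. ∎

*Proof of the Corollary.* Intersect the exceptional sets of Theorem 2 over $A=1,2,\dots$. The intersection has dimension zero. Outside it the lower bound in (1.4) holds, and the upper bound is (1.2).

The tables with a given number of scatterers form an open subset of the separable Fréchet space of tuples of smooth functions on the circle. Since $C(t)$ depends continuously on the table and on $t$, the set where (1.4) fails for all $a,A,\Delta$ is Borel. Its part in $\mathcal U$ meets every line of direction $\psi$ in a Lebesgue null set, so that part is shy. Countably many such neighbourhoods cover all tables, and a countable union of shy sets is shy, [HSY]. ∎

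## §*Appendix. Shadowing by normal orbits.*

A *chain* is a sequence of boundary points $q_0,\dots,q_m$ joined by free flights, with no reflection law imposed.

**Lemma A.** *There are $\beta,\lambda_*>0$, uniform in $\mathcal U_0$, with the following property. Let $0<\lambda_i\le\lambda_*$ satisfy $e^{-\beta}\le\lambda_{i+1}/\lambda_i\le e^\beta$. Suppose that, for $0\le i\le m$, the flights of a chain adjacent to $q_i$ have margins at least $\lambda_i$ and $|\partial\mathcal L/\partial r_i|\le\lambda_i^5$. Then there is a normal orbit $q'$ with the same itinerary, with $|q_i'-q_i|\lesssim\lambda_i^3$ and with margins at least $\lambda_i/2$.*

*Proof.* Let $c_i^-,c_i^+$ be the cosines of the incoming and outgoing flights at $q_i$. Put $c_i=c_i^+$ for $i<m$, and $c_m=c_m^-$. At an interior point the two sines differ by at most $\lambda_i^5$, so $c_i^-/c_i^+=1+O(\lambda_i^3)$.

The Hessian $\mathcal M$ of $\mathcal L$ is tridiagonal, with
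$$\mathcal M_{ii}=\mathcal K_i(c_i^-+c_i^+)+\frac{(c_i^-)^2}{\tau_{i-1}}+\frac{(c_i^+)^2}{\tau_i},\qquad|\mathcal M_{i,i+1}|=\frac{c_i^+c_{i+1}^-}{\tau_i},\tag{A.1}$$
where the missing terms are omitted at the ends.

In the matrix $\mathcal M_{ij}/(c_ic_j)$ each diagonal entry exceeds the sum of the moduli of the other entries of its row by at least $\min\mathcal K-O(\lambda_*)$. For small $\beta$ and $\lambda_*$ this dominance survives conjugation by the weights $\lambda_i^4$. Since $c_i\ge\lambda_i$, there is a constant $C_1$ such that
$$|f_i|\le\lambda_i^5\ \text{ for all }i\quad\Longrightarrow\quad|(\mathcal M^{-1}f)_i|\le C_1\lambda_i^3\ \text{ for all }i.\tag{A.2}$$

Consider the map $z\mapsto z-\mathcal M^{-1}\nabla\mathcal L(r+z)$ on the ball of radius $2C_1$ for the norm $\max_i|z_i|/\lambda_i^3$. The third derivatives of $\mathcal L$ are bounded and couple only neighbouring indices. So on this ball the entries of the $i$-th row of the Hessian change by $O(\lambda_i^3)$. By (A.2) the map has Lipschitz constant $O(\lambda_*)$, and it moves the origin by at most $C_1$. It therefore has a fixed point, which is a critical point of $\mathcal L$.

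The margins change by $O(\lambda_i^3)$, so the critical point is a normal orbit. ∎

## *References.*

[BBM] P. Bálint, O. Butterley, I. Melbourne: *Polynomial decay of correlations for flows, including Lorentz gas examples*, Commun. Math. Phys. 368 (2019).

[BDL] V. Baladi, M. Demers, C. Liverani: *Exponential decay of correlations for finite horizon Sinai billiard flows*, Invent. Math. 211 (2018).

[BS] L. Bunimovich, Ya. Sinai: *Statistical properties of Lorentz gas with periodic configuration of scatterers*, Commun. Math. Phys. 78 (1981).

[C1] N. Chernov: *Decay of correlations and dispersing billiards*, J. Stat. Phys. 94 (1999).

[C2] N. Chernov: *A stretched exponential bound on time correlations for billiard flows*, J. Stat. Phys. 127 (2007).

[CCL] G. Canestrari, S. Chen, C. Liverani: *Sinai billiards and the Lorentz gas in dimension three*, arXiv:2612.34990.

[CD] N. Chernov, D. Dolgopyat: *Brownian Brownian motion I*, Mem. Amer. Math. Soc. 198 (2009).

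[CE] P. Collet, J.-P. Eckmann: *Liapunov multipliers and decay of correlations in dynamical systems*, J. Stat. Phys. 115 (2004).

[CM] N. Chernov, R. Markarian: *Chaotic billiards*, Amer. Math. Soc., 2006.

[DJ] D. Dolgopyat, D. Jakobson: *On small gaps in the length spectrum*, arXiv:1602.04532.

[DK] K. Drach, V. Kaloshin: *Prevalence of sparsity for negatively curved metrics*, arXiv:2610.12351.

[DL] M. Demers, C. Liverani: *Projective cones for sequential dispersing billiards*, Commun. Math. Phys. 401 (2023).

[DR] N. V. Dang, G. Rivière: *Poincaré series and linking of Legendrian knots*, arXiv:2005.13235.

[DZ] M. Demers, H.-K. Zhang: *Spectral analysis of the transfer operator for the Lorentz gas*, J. Mod. Dyn. 5 (2011).

[FM] B. Friedman, R. F. Martin: *Behavior of the velocity autocorrelation function for the periodic Lorentz gas*, Physica D 30 (1988).

[GG] P. L. Garrido, G. Gallavotti: *Billiards correlation functions*, J. Stat. Phys. 76 (1994).

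[H] M. Hochman: *On self-similar sets with overlaps and inverse theorems for entropy*, Ann. of Math. 180 (2014).

[HSY] B. Hunt, T. Sauer, J. Yorke: *Prevalence: a translation-invariant "almost every" on infinite-dimensional spaces*, Bull. Amer. Math. Soc. 27 (1992).

[JZ] L. Jin, M. Zworski: *A local trace formula for Anosov flows*, with appendices by F. Naud, Ann. Henri Poincaré 18 (2017).

[K] A. Katok: *Lyapunov exponents, entropy and periodic orbits for diffeomorphisms*, Publ. Math. IHÉS 51 (1980).

[M] I. Melbourne: *Rapid decay of correlations for nonuniformly hyperbolic flows*, Trans. Amer. Math. Soc. 359 (2007).

[N] F. Naud: *Entropy and decay of correlations for real analytic semi-flows*, Ann. Henri Poincaré 10 (2009).

[S] Ya. Sinai: *Dynamical systems with elastic reflections*, Russian Math. Surveys 25 (1970).

[Sc] E. Schenck: *Exponential gaps in the length spectrum*, arXiv:1806.06764.

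[T] D. Thomine: *Sinai billiard maps with Ruelle resonances*, arXiv:2002.11035.

[Y] L.-S. Young: *Statistical properties of dynamical systems with some hyperbolicity*, Ann. of Math. 147 (1998).
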